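\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathrsfs}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem*{coro}{Corollary}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}\newcommand{\B}{\mathbf B}\newcommand{\OO}{\mathscr O}
\newcommand{\calP}{\mathscr P}\newcommand{\calL}{\mathscr L}
\newcommand{\val}{\operatorname{val}}\newcommand{\ord}{\operatorname{ord}}

\title[Generic non-vanishing of $p$-adic heights]{Generic non-vanishing of $p$-adic heights of Heegner points\\ at a prime of multiplicative reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a modular elliptic curve over a totally real field with at least two primes above $p$. Suppose that $A$ has multiplicative reduction at one of them, of degree one and inert in a given CM extension. Under standard hypotheses on the other places, we prove that the cyclotomic $p$-adic heights of Heegner points on $A$ are generically non-zero on the identity component of the anticyclotomic family. These curves have no complex multiplication, and nothing is assumed about their ranks, Tamagawa numbers or residual representations.

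The proof rests on an exact formula: along the characters unramified at the multiplicative prime, the function interpolating the heights is an $\calL$-invariant times a product of Waldspurger periods.
\end{abstract}

\maketitle

\section{Introduction}

The $p$-adic Gross--Zagier formula of \cite{Dis17} equates a $p$-adic height with the derivative of a $p$-adic $L$-function, and it interpolates to anticyclotomic families. Its two sides are expected not to vanish identically. Theorem E of that paper asserts this for abelian varieties with complex multiplication. Theorem \ref{A} below gives generic non-vanishing for a class of elliptic curves without complex multiplication. It follows from a criterion valid over every totally real field (Theorem \ref{B}), which follows in turn from a formula relating heights to toric periods (Theorem \ref{C}).

These results fall short of Schneider's conjecture that $p$-adic heights are always non-degenerate. They decide it for no character prescribed in advance, and they say nothing about curves with good reduction at all primes above $p$.

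\subsection{Heegner points and $p$-adic heights}
Let $F$ be a totally real field of degree $d$, $E/F$ a CM extension, $p$ any prime, and $A/F$ a modular elliptic curve of conductor $N$. We assume throughout that
\begin{itemize}
\item $A$ has good ordinary or multiplicative reduction at every prime above $p$;
\item $A$ has multiplicative reduction at a fixed prime $v\mid p$ which is inert in $E$.
\end{itemize}
Let $q\in F_v^\times$ be the Tate period of $A$, and put
$$b=\ord_v(q),\qquad \calL_v=b^{-1}\log_p N_{F_v/\Q_p}(q).$$
If $j(A)\in F_v$ lies in $\Q_p$, then $q\in\Q_p$. As $q$ is transcendental \cite{BDGP}, we then have $\calL_v\neq0$. This applies whenever $F_v=\Q_p$ or $j(A)\in\Q$.

By an \emph{anticyclotomic character} we mean a finite order character $\chi$ of $E^\times\A^{\infty,\times}\backslash E_{\A^\infty}^\times$. Let $\B\supset E_\A$ be a totally definite incoherent quaternion algebra whose Shimura curve $X=\varprojlim X_U$ parametrises $A$. As in \cite[\S1.1]{Dis17}, the parametrisations form an irreducible representation $\pi$ of $\B^{\infty\times}$ over $\Q$, with trivial central character. A point $P\in X^{E^\times}$ gives Heegner points
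$$P(f,\chi)\in A(\chi)=(A(E^{\rm ab})\otimes\chi)^{{\rm Gal}(E^{\rm ab}/E)},\qquad f\in\pi.$$

Let $\langle\,,\,\rangle$ be the canonical cyclotomic $p$-adic height pairing, normalised as in \S\ref{sec:heights}. We call $\chi$ \emph{non-degenerate} if
$$\langle P(f_1,\chi),P(f_2,\chi^{-1})\rangle\neq0$$
for some $\B$ and some $f_1,f_2\in\pi$. Since $A$ has no complex multiplication, a non-zero Heegner point spans $A(\chi)$ by \cite[Theorem 3.2]{Nek}. Hence Schneider's conjecture holds for $A(\chi)\times A(\chi^{-1})$ at every non-degenerate $\chi$.

\subsection{Generic non-vanishing}
Let $\Gamma\cong\Z_p^d$ be the Galois group of the anticyclotomic $\Z_p^d$-extension of $E$.

\begin{theoA}\label{A}
Suppose that
\begin{itemize}
\item $\calL_v\neq0$, as is the case if $F_v=\Q_p$;
\item there is a prime $v'\neq v$ above $p$, and $A$ has good reduction at the primes above $p$ other than $v$, $v'$;
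\item $N$ is prime to the discriminant of $E/F$;
\item $d+\#\{w\nmid p\ \text{inert in }E:\ \ord_w(N)\text{ is odd}\}$ is odd.
\end{itemize}
Then all but $O(p^{(d-1)n})$ of the $p^{dn}$ characters of $\Gamma/\Gamma^{p^n}$ are non-degenerate.
\end{theoA}

The last condition says that the root number is generically $-1$, so it cannot be dropped. Theorem \ref{A} applies, for example, to any elliptic curve over $\Q$ with multiplicative reduction at $p$, viewed over any real quadratic field in which $p$ splits, and to every $E$ satisfying the stated local conditions.

The space $A(\chi)$ pairs only with $A(\chi^{-1})$, which gives the following consequence.

\begin{coro}
In the situation of Theorem \ref{A}, let $E_n$ be the fixed field of $\Gamma^{p^n}$. The cyclotomic $p$-adic height pairing on $A(E_n)$ has rank at least $[E_n:E]\,(1-O(p^{-n}))$.
\end{coro}

The next theorem allows any $F$ and other components of the anticyclotomic family.

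\begin{theoA}\label{B}
Suppose that $\calL_v\neq0$. Let $\chi_0$ be an anticyclotomic character which is unramified at $v$ and ramified at every other prime above $p$ where $A$ has multiplicative reduction. If
$$L(A_E,\chi_0,1)\neq0,$$
then $\chi_0\psi$ is non-degenerate for all but $O(p^{(d-1)n})$ characters $\psi$ of $\Gamma/\Gamma^{p^n}$.

Moreover, let $\Gamma'\cong\Z_p$ be any quotient of $\Gamma$ which is ramified at $v$. Then $\chi_0\psi$ is non-degenerate for all but finitely many finite order characters $\psi$ of $\Gamma'$.
\end{theoA}

\subsection{From heights to toric periods}
Suppose that $\B$ is split above $p$. Let $B'$ be the totally definite quaternion algebra over $F$ obtained from $\B$ by changing the invariant at $v$, and let $\pi'$ be the automorphic representation of $B'^\times$ attached to $A$.

Let $f\in\pi$ be a newvector at the primes above $p$, and let $G$ be the Galois group of the anticyclotomic tower of conductor $p^\infty$ and of a sufficiently deep fixed tame level. For a finite order character $\chi$ of $G$, we define a $p$-stabilised Heegner point $\calP(\chi)\in A(\chi)$ in \eqref{defP}. If $\chi$ is unramified at $v$, this point vanishes, and we define instead a toric period $\Theta(\chi)$ of $\pi'$ in \eqref{defTheta}. Let $R\in\Z[G]$ be any of the explicit elements \eqref{defR}.

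\begin{theoA}\label{C}
There is a unique $\mu\in\Z_p[[G]]\otimes\Q$ such that, for every finite order character $\chi$ of $G$,
$$\chi(\mu)=\chi(R)\,\chi^{-1}(R)\cdot
\begin{cases}
\langle\calP(\chi),\calP(\chi^{-1})\rangle&\text{if $\chi$ is ramified at $v$,}\\[3pt]
-\dfrac{2\calL_v}{b}\,\Theta(\chi)\,\Theta(\chi^{-1})&\text{if $\chi$ is unramified at $v$.}
\end{cases}$$
\end{theoA}

\subsection{History and related work}

\subsubsection*{The conjecture}
The non-degeneracy of cyclotomic heights was put forward by Schneider \cite{Sch}. Its anticyclotomic form goes back to Mazur \cite{Maz} and Perrin-Riou \cite{PR}. It is what prevents the Gross--Zagier formulas in families of Howard \cite{How} and Disegni \cite{Dis17} from reading $0=0$. The formula of \cite{Dis17} assumes that the primes above $p$ split in $E$; non-split primes, such as our $v$, are treated in \cite{Dis23}. We use neither formula.

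\subsubsection*{Known cases}
With complex multiplication, there are the theorems of Bertrand \cite{Ber}, Rubin \cite[Appendix]{AH} and Burungale--Disegni \cite{BuD}. Without it, one knows in analytic rank one over $\Q$ that at least one of the two heights attached to the Frobenius eigenvalues is non-zero \cite{BPS}; see also \cite{AKS}. That argument does not single out the canonical height.

\subsubsection*{The closest work}
Bertolini and Darmon \cite{BD} discovered, over $\Q$, that Heegner points of $p$-power conductor at an inert multiplicative prime compute a definite toric period through their images in groups of components. Proposition \ref{red} is a version of their idea over $F$. For $F=\Q$ and the trivial character, Theorem \ref{C} is essentially a reformulation of their formula, whose bearing on exceptional zeros is discussed in \cite{Dis20}. Using \cite{BDGP} to show that an exceptional zero formula is non-trivial is also classical.

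At a single character, this gives nothing when the complex $L$-value vanishes. Our point is that, over a field with a second prime above $p$, the formula holds along a positive-dimensional part of the family. There the theorem of Cornut--Vatsal \cite{CV07} always supplies a non-zero value.

\subsection{Outline of proofs and organisation of the paper}
In \S\ref{sec:points} we construct a norm-compatible sequence of Heegner points. In \S\ref{sec:red} we compute the valuations of their Tate parameters above $v$ in terms of an automorphic form on $B'^\times$.

In \S\ref{sec:heights} we show that, after applying $R$, all their local heights have bounded denominators except for one explicit term at $v$. This term is invariant under inertia. Subtracting it therefore produces a bounded measure without changing the values at characters ramified at $v$. The theorems are deduced in \S\ref{sec:proofs}, with the help of a local non-vanishing statement proved in the Appendix.

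\subsection{Notation}
We write $\A$ for the ad\`eles of $F$, and $\varpi_w$, $q_w$ for a uniformiser and the cardinality of the residue field at a finite place $w$. We fix embeddings of $\overline\Q$ into $\C$ and $\overline\Q_p$, and an $E$-embedding $\overline E\subset\overline E_v$. The valuation $\val$ on $\overline E_v$ has $\val(\varpi_v)=1$.

The curve $A$ is a Tate curve over $E_v$, and we fix an isomorphism $A(\overline E_v)=\overline E_v^\times/q^\Z$ defined over $E_v$. It induces a homomorphism $\val\colon A(\overline E)\to\Q/\Z$. The reciprocity map $t\mapsto\sigma_t$ is normalised so that $\sigma_t(f(P))=(tf)(P)$ for $f\in\pi$.

\section{Heegner points}\label{sec:points}

From now on $\B$ is split above $p$.

\subsection{A local construction}
Let $w\mid p$. Identify $\B_w$ with ${\rm End}_{F_w}(E_w)$ compatibly with the embedding of $E_w$, and consider the tree of homothety classes of lattices in $E_w$. For $n\geq0$ let
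$$\OO_{w,n}=\OO_{F,w}+\varpi_w^n\OO_{E,w},$$
and let $x_n$ be the corresponding vertex. We use the following standard facts.
\begin{itemize}
\item Every vertex is an $E_w^\times$-translate of a unique $x_n$, and the stabiliser of $x_n$ is $F_w^\times\OO_{w,n}^\times$.
\item For $n\geq1$, the group $\OO_{w,n}^\times/\OO_{w,n+1}^\times$ acts simply transitively on the $q_w$ neighbours of $x_n$ other than $x_{n-1}$. One of them is $x_{n+1}$.
\item Let $s\in\{0,1,2\}$ be the number of primes $\mathfrak w$ of $E$ of residue degree one over $w$. The neighbours of $x_0$ are the $s$ vertices $\varpi_{\mathfrak w}x_0$ and the $q_w+1-s$ translates of $x_1$ under $\OO_{w,0}^\times/\OO_{w,1}^\times$.
\end{itemize}

Let $\Omega_w$ be the set of vertices if $A$ has good reduction at $w$, and the set of oriented edges otherwise. Taking $x_0$, respectively $(x_0,x_1)$, as base point, we have $\Omega_w=\B_w^\times/F_w^\times U_w$ with $U_w$ maximal compact, respectively Iwahori. The space $\pi_w^{U_w}$ is a line. For $f$ in it and $\omega\in\Omega_w$ represented by $g$, write $\omega f=gf$.

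In the good case we have
\begin{equation}\label{rel1}
\sum_{y\sim x}yf=a_w\,xf,
\end{equation}
and we let $\alpha_w\in\Z_p^\times$ be the unit root of $T^2-a_wT+q_w$. In the multiplicative case $\pi_w$ has no spherical vector, and the Atkin--Lehner involution acts on $\pi_w^{U_w}$ by a sign. So for some $\alpha_w=\pm1$ we have
\begin{equation}\label{rel2}
\sum_{y\sim x}(x,y)f=0,\qquad (y,x)f=-\alpha_w\,(x,y)f.
\end{equation}

For $n\geq1$ define $D_{w,n}\in\Z_p[\Omega_w]$ by
$$D_{w,n}=\begin{cases}\alpha_w^{-n}(x_n-\alpha_w^{-1}x_{n-1})&\text{in the good case,}\\ \alpha_w^{-n}\,(x_{n-1},x_n)&\text{in the multiplicative case.}\end{cases}$$

\begin{lemm}\label{trace}
For $f\in\pi_w^{U_w}$ and $n\geq1$ we have
$$\sum_{t\in\OO_{w,n}^\times/\OO_{w,n+1}^\times}tD_{w,n+1}f=D_{w,n}f.$$
If $w=v$, then also $\sum_{t\in\OO_{v,0}^\times/\OO_{v,n}^\times}tD_{v,n}f=0$.
\end{lemm}

\begin{proof}
In the good case, \eqref{rel1} shows that the first sum is
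$$\alpha_w^{-n-1}\bigl((a_w-q_w\alpha_w^{-1})x_n-x_{n-1}\bigr)f=D_{w,n}f.$$
In the multiplicative case, \eqref{rel2} shows that it is $-\alpha_w^{-n-1}(x_n,x_{n-1})f=D_{w,n}f$.

This reduces the second assertion to $n=1$. As $v$ is inert, the sum then runs over all edges leaving $x_0$, and it vanishes by \eqref{rel2}.
\end{proof}

\subsection{Norm-compatible points}\label{tower}
Let $U_p=\prod_{w\mid p}U_w$ and $f\in\pi^{U_p}$. Both cases of Theorem \ref{C} are homogeneous of degree two in $f$, so we may replace $f$ by a multiple. We thus assume that $f$ is a morphism $X_U\to A$ fixed by $\A^{\infty,\times}U_p$, and that \eqref{rel1} and \eqref{rel2} hold as identities of morphisms. Only finitely many conditions are involved, since the relations at the base points imply all the others by translation.

Let $V^p\subset E_{\A^{p\infty}}^\times$ be a compact open subgroup fixing $f$, small enough that
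$$E^\times\cap\A^{\infty,\times}V^p\OO_{E,p}^\times=F^\times.$$
This is possible because $t/\bar t$ is a root of unity for every $t$ in the intersection. For $n\geq0$ let $H_n/E$ be the abelian extension with group
$$G_n=E_{\A^\infty}^\times\Big/E^\times\A^{\infty,\times}V^p\prod_{w\mid p}\OO_{w,n}^\times,$$
and let $G=\varprojlim G_n$. It has $\Gamma$ as a quotient.

By the choice of $V^p$, the group $\prod_{w\mid p}\OO_{w,0}^\times/\OO_{w,n}^\times$ embeds into $G_n$. Since $E_v^\times=F_v^\times\OO_{v,0}^\times$, the decomposition and inertia groups of $v$ in $G_n$ coincide. We denote them by $I_n$; for $n\geq1$ their order is
$$e_n=(q_v+1)q_v^{n-1}.$$

For $n\geq1$ put $D_n=\bigotimes_{w\mid p}D_{w,n}$ and
$$y_n=(D_nf)(P)\in A(H_n)\otimes\Z_p.$$
By Lemma \ref{trace}, ${\rm Tr}_{H_{n+1}/H_n}\,y_{n+1}=y_n$, and $y_n$ is a $\Z_p$-linear combination of points of $A(H_n)$ whose $I_n$-trace is zero. For a character $\chi$ of $G_n$ we set
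\begin{equation}\label{defP}
\calP(\chi)=\sum_{\sigma\in G_n}\chi(\sigma)\,\sigma y_n=|G_n|\cdot P(D_nf,\chi).
\end{equation}
This is independent of $n$, and it vanishes if $\chi$ is unramified at $v$.

\section{Reduction at $v$}\label{sec:red}

\subsection{The supersingular annuli}
Let $W$ be the ring of integers in the completion of the maximal unramified extension of $F_v$. Let $U=U^vU_v$ with $U^v$ sufficiently small, and let $g_n\in\B_v^\times$ represent the edge $(x_{n-1},x_n)$. We recall three facts. For the first two see \cite{Car}, \cite{Jar} and \cite[\S3]{CV05}. The third is \cite[Proposition 5.3]{Gro}, applied to Shimura curves as in \cite[\S5]{Zha}.
\begin{enumerate}
\item[(a)] The curve $X_U$ has a regular model over $W$. Its special fibre is the union of two smooth curves $Z_0$, $Z_1$ crossing at the supersingular points. At each of these points the completed local ring is $W[[x,y]]/(xy-\varpi_v)$, with $x$ an equation for $Z_0$. The transition maps in $U^v$ and the action of $\B^{v\infty\times}$ are \'etale and preserve $Z_0$.
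\item[(b)] The supersingular points are $\B^{v\infty\times}$-equivariantly parametrised by
$$B'^\times\backslash B'^\times_{\A^\infty}/U^v\OO_{B'_v}^\times.$$
One can choose an embedding $E\subset B'$, agreeing with $E_\A\subset\B$ away from $v$, and choose the parametrisation so that each translate $Pg_n$ reduces to the class of an element of $B_v'^\times$.
\item[(c)] The point $Pg_n$ is defined over a totally ramified extension $W_n/W$ of degree $e_n$. The formal module attached to the vertex $x_n$ is a quasi-canonical lifting of level $n$, and its Lubin--Tate parameter is a uniformiser of $W_n$.
\end{enumerate}

\begin{prop}\label{red}
There are a $\B^{v\infty\times}$-equivariant isomorphism
$$\pi^{U_v}\otimes\C\longrightarrow\pi',\qquad f\longmapsto\varphi_f,$$
and signs $\varepsilon_n=\pm1$, with the following property. If $f\in\pi^{U_v}$ is a morphism, then $\varphi_f$ takes values in $\Z$, and for all $n\geq1$
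$$\val\bigl((g_nf)(P)\bigr)\equiv\varepsilon_n\,\frac{\varphi_f(1)}{e_n}\pmod\Z.$$
\end{prop}

\begin{proof}
Let $f\colon X_U\to A$ be a morphism. The points reducing to a supersingular point $z$ form the annulus $0<\val(x)<1$. Its Berkovich space is simply connected, so on it $f$ lifts to an invertible analytic function through $\mathbf G_m\to\mathbf G_m/q^\Z$. Such a function has the form
\begin{equation}\label{lift}
c\,x^m(1+h),\qquad c\in W[1/p]^\times,\quad m\in\Z,\quad |h|<1.
\end{equation}
Set $\varphi_f(z)=m$. This is additive in $f$ and independent of the lift. By (a) it is independent of the level and equivariant, and by (b) it is an automorphic form on $B'^\times$.

Suppose that $\varphi_f=0$. The continuous map $\val\circ f\colon X_U^{\rm an}\to\mathbf R/b\Z$ is constant on each residue disc, because an invertible function on a disc has constant valuation. It is also constant on each annulus. Hence it is constant on each connected component. Then $f$ lifts to an analytic function on each component, which is constant by properness. So $f\mapsto\varphi_f$ is injective on $\pi^{U_v}$. Now $\pi'_v$ is an unramified character of order at most two, and $\pi^{U_v}\otimes\C\cong\pi'^{\,v}$. By strong multiplicity one, the image of the complexified map is $\pi'$.

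Consider the coordinates $x,y\in W_n$ of $Pg_n$. The Lubin--Tate parameter of (c) is the value of a function in the maximal ideal of the local ring, which is generated by $x$ and $y$. So one of the two coordinates is a uniformiser of $W_n$. Since $\val(x)+\val(y)=1$, we get $\val(x)\equiv\pm1/e_n$ modulo $\Z$. By (a) the sign does not depend on the level.

By (b), the value of $\varphi_f$ at the reduction of $Pg_n$ is $\pm\varphi_f(1)$, again with a sign independent of $f$. The congruence now follows from \eqref{lift}, as $\val(c)\in\Z$.
\end{proof}

\subsection{Theta elements}
Return to the vector $f$ of \S\ref{tower}, and let $D_n^v=\bigotimes_{w\mid p,\,w\neq v}D_{w,n}$. The restriction of $D_n^v\varphi_f$ to $E_{\A^\infty}^\times$ is a function
$$\varphi_n\colon G_n/I_n\longrightarrow\Z_p.$$
For a character $\chi$ of $G_n/I_n$ we put
\begin{equation}\label{defTheta}
\Theta(\chi)=\sum_{\sigma\in G_n/I_n}\chi(\sigma)\,\varphi_n(\sigma).
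\end{equation}
By Lemma \ref{trace} this is independent of $n$.

Let $k_n=e_n\val\colon A(H_n)\to\Z/e_n\Z$, extended $\Z_p$-linearly. Every class in $G_n/I_n$ is represented by an id\`ele $t$ with $t_v=1$. Applying Proposition \ref{red} to the translates of $f$ occurring in $tD_n^vf$ gives
\begin{equation}\label{kphi}
k_n(\sigma y_n)\equiv\pm\varphi_n(\sigma)\pmod{e_n\Z_p}\qquad(\sigma\in G_n),
\end{equation}
with a sign depending only on $n$.

\section{$p$-adic heights}\label{sec:heights}

\subsection{Local and global heights}
Let $L/E$ be a finite extension. For a finite place $u$ of $L$, let $\ell_u\colon L_u^\times\to\Z_p$ be $\log_p\circ N_{L_u/\Q_p}$ if $u\mid p$, and $\log_p|\cdot|_u$ otherwise.

The canonical height of Mazur and Tate \cite{MT83,MT91} is a quadratic form $h_L$ on $A(L)$, given for $y\neq0$ by $h_L(y)=\sum_u\lambda_u(y)$. Let $\Delta$ and $\psi_m$ be the discriminant and the division polynomials of a minimal equation at $u$. The local terms satisfy
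\begin{equation}\label{fe}
\lambda_u(my)=m^2\lambda_u(y)+\ell_u(\psi_m(y))-\tfrac{m^2-1}{12}\,\ell_u(\Delta)\qquad(my\neq0).
\end{equation}
They are therefore determined by their values on the following subgroups $A^*(L_u)$ of finite index.
\begin{itemize}
\item If $u\nmid p$, then $A^*(L_u)$ consists of the points with non-singular reduction, and on it
$$\lambda_u(y)=\ell_u(\varpi_u)\bigl(\tfrac12\max\{0,-\ord_u x(y)\}+\tfrac1{12}\ord_u\Delta\bigr).$$
\item If $u\mid p$, then $A^*(L_u)$ is the kernel of reduction in the good case, and the group of points with non-singular reduction in the multiplicative case. On it
$$\lambda_u(y)=\tfrac1{12}\,\ell_u\bigl(\sigma_u(y)^{12}\Delta\bigr),$$
where $\sigma_u$ is the $p$-adic sigma function.
\end{itemize}
In every case
\begin{equation}\label{int}
\lambda_u(y)\in\tfrac1{12}\Z_p\qquad\text{for }0\neq y\in A^*(L_u).
\end{equation}

Put $\langle y,y'\rangle_L=h_L(y+y')-h_L(y)-h_L(y')$. The pairing $\langle\,,\,\rangle=[L:E]^{-1}\langle\,,\,\rangle_L$ is independent of $L$ and Galois invariant. Up to a non-zero rational factor, it is the pairing of \cite{Dis17} composed with the cyclotomic logarithm \cite{IW}.

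\begin{lemm}\label{tate}
Let $u\mid v$, let $t\in L_u^\times$ represent a point $y\neq0$, and put $r=\val(t)/b$. Then
$$\lambda_u(y)\equiv r\,\ell_u(t)-\tfrac12r^2\ell_u(q)\pmod{\tfrac1{12}\Z_p}.$$
\end{lemm}

\begin{proof}
Let
$$\theta(t)=(t^{1/2}-t^{-1/2})\prod_{j\geq1}(1-q^jt)(1-q^jt^{-1}).$$
For a unit $t$ we have $\sigma_u(y)^{12}\Delta=q\,\theta(t)^{12}$. Consider the function
$$\tfrac1{12}\ell_u\bigl(q\,\theta(t)^{12}\bigr)+r\,\ell_u(t)-\tfrac12r^2\ell_u(q).$$
Since $\theta(qt)=-q^{-1/2}t^{-1}\theta(t)$, replacing $t$ by $qt$ subtracts $\ell_u(t)+\frac12\ell_u(q)$ from the first term and adds the same quantity to the other two. So the function descends to $A(L_u)-\{0\}$.

It satisfies \eqref{fe}: the first term does by the multiplication formula for $\theta$, and the rest is homogeneous of degree two in $t$. It agrees with $\lambda_u$ when $r=0$. Hence it equals $\lambda_u$. Its first term lies in $\frac1{12}\Z_p$.
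\end{proof}

\subsection{The denominators}

\begin{prop}\label{denom}
Let $y,y'\in A(H_n)$ have $I_n$-trace zero and lie in $A^*(H_{n,u})$ for every finite place $u\nmid v$. Then
$$b^2\,\langle y,y'\rangle_{H_n}\equiv\frac{2b\calL_v}{e_n}\sum_{\sigma\in G_n/I_n}k_n(\sigma y)\,k_n(\sigma y')\pmod{\tfrac1{12}\Z_p}.$$
\end{prop}

The right-hand side is well defined modulo $\Z_p$, because $b\calL_v\in\Z_p$.

\begin{proof}
By polarisation it suffices to compute $b^2h_{H_n}(y)$ for $y\neq0$. By \eqref{int}, only the places above $v$ contribute.

Let $u$ be the place given by our fixed embedding, and let $t\in H_{n,u}^\times$ represent $y$. The group of $H_{n,u}/E_v$ is $I_n$, so the trace condition says that $N_{H_{n,u}/E_v}(t)=q^m$ for some $m\in\Z$. Taking valuations and logarithms, and using $[E_v:F_v]=2$, we find
$$r=m/e_n,\qquad k_n(y)\equiv bm,\qquad \ell_u(t)=2m\,b\calL_v,\qquad\ell_u(q)=2e_n\,b\calL_v.$$
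Lemma \ref{tate} then gives $\lambda_u(y)\equiv m^2b\calL_v/e_n$, and so
$$b^2\lambda_u(y)\equiv\frac{b\calL_v}{e_n}\,k_n(y)^2\pmod{\tfrac1{12}\Z_p}.$$
The places above $v$ are permuted simply transitively by $G_n/I_n$. Summing over them gives the result.
\end{proof}

We next bring arbitrary points into the groups $A^*$, uniformly in $n$. The extension $H_n/H_0$ is unramified outside $p$, and N\'eron models commute with unramified base change. Hence there is an integer $c\geq1$ with $c\,A(H_{n,u})\subset A^*(H_{n,u})$ for all $n$ and all $u\nmid p$.

For each prime $\mathfrak w\mid p$ of $E$ other than $v$, choose $R_{\mathfrak w}\in\Z[G]$ as follows.
\begin{itemize}
\item If $A$ has good reduction at $\mathfrak w$, let $\phi\in G$ lift the arithmetic Frobenius and put $R_{\mathfrak w}=\phi^2-a_{\mathfrak w}\phi+q_{\mathfrak w}$. It kills the reduction of every point at every place above $\mathfrak w$.
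\item If $A$ has multiplicative reduction at $\mathfrak w$, let $\gamma\in G$ be any element of the inertia group and put $R_{\mathfrak w}=\gamma-1$. Inertia preserves the valuations of Tate parameters, so the image of $R_{\mathfrak w}$ has non-singular reduction at every place above $\mathfrak w$.
\end{itemize}
Then
\begin{equation}\label{defR}
R=c\prod_{\mathfrak w\neq v}R_{\mathfrak w}
\end{equation}
sends $A(H_n)$ into $A^*(H_{n,u})$ for all $n$ and all finite $u\nmid v$.

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{C}]
Uniqueness is clear. Write $R=\sum_\gamma r_\gamma\gamma$ and put
$$z_n=Ry_n,\qquad\Phi_n(\sigma)=\sum_\gamma r_\gamma\,\varphi_n(\sigma\gamma).$$
Define two elements of $\Q_p[G_n]$ by
$$\nu_n=\sum_{\tau\in G_n}\langle z_n,\tau z_n\rangle_{H_n}\,\tau^{-1},\qquad
\delta_n=\frac1{e_n}\sum_{\tau\in G_n}\ \sum_{\sigma\in G_n/I_n}\Phi_n(\sigma)\Phi_n(\sigma\tau)\,\tau^{-1}.$$

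Let $\chi$ be a character of $G_n$. Galois invariance of the pairing gives
$$\chi(\nu_n)=\chi(R)\chi^{-1}(R)\,\langle\calP(\chi),\calP(\chi^{-1})\rangle,$$
which is zero if $\chi$ is unramified at $v$. The coefficients of $\delta_n$ are invariant under $I_n$, so $\chi(\delta_n)=0$ if $\chi$ is ramified at $v$. If $\chi$ is unramified at $v$, then since $|I_n|=e_n$ we have
$$\chi(\delta_n)=\chi(R)\chi^{-1}(R)\,\Theta(\chi)\Theta(\chi^{-1}).$$

Thus
$$\mu_n=\nu_n-\frac{2\calL_v}{b}\,\delta_n$$
takes the values required in the theorem. These values do not depend on $n$, so the $\mu_n$ are compatible under the projections $G_{n+1}\to G_n$.

The elements $z_n$ and $\tau z_n$ are $\Z_p$-linear combinations of points satisfying the hypotheses of Proposition \ref{denom}. By \eqref{kphi}, $k_n(\sigma z_n)\equiv\pm\Phi_n(\sigma)$ modulo $e_n$, with a sign independent of $\sigma$. The proposition therefore shows that all coefficients of $\mu_n$ lie in $(12b^2)^{-1}\Z_p$. This bound is independent of $n$, and we take $\mu=\varprojlim\mu_n$.
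\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We use Waldspurger's theorem \cite{Wal}, in the form of \cite[Chapter 1]{YZZ}. As $L(A_E,\chi_0,1)\neq0$, there is a quaternion algebra $B'\supset E$ over $F$ such that the toric period
$$\varphi\longmapsto\int_{E^\times\A^\times\backslash E_\A^\times}\varphi(t)\chi_0(t)\,dt$$
is non-zero on the representation $\pi'$ of $B'^\times$ attached to $A$. By local multiplicity one, this functional is a product of non-zero local functionals. Translating by an element of $B'^\times$ which induces conjugation on $E$ shows that the same holds for $\chi_0^{-1}$.

The algebra $B'$ is totally definite, since the weight is two and $\chi_0$ has finite order. Its behaviour above $p$ is as follows.
\begin{itemize}
\item It is split at the good primes, where the local representation is a principal series.
\item It is split at the multiplicative primes $w\neq v$. Otherwise $\pi'_w$ would be an unramified character, whereas $\chi_{0,w}$ is ramified.
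\item It is ramified at $v$. Otherwise the local functional would be $E_v^\times$-invariant, and by Lemma \ref{trace} and \eqref{rel2} it would kill every translate of the newvector.
\end{itemize}
Let $\B$ be obtained from $B'$ by changing the invariant at $v$. It is incoherent and split above $p$, and its Shimura curve parametrises $A$.

By Proposition \ref{red}, the prime-to-$p$ parts of the two period functionals define non-zero linear forms on $\pi^{U_p}\otimes\C$. Choose $f\in\pi^{U_p}$ outside both kernels, and choose $V^p$ inside the kernel of $\chi_0$. By Lemma \ref{local}, the local functionals at the primes $w\neq v$ above $p$ do not kill $D_{w,n}f_w$ for large $n$. Hence
$$\Theta(\chi_0)\,\Theta(\chi_0^{-1})\neq0.$$

At a good prime $\mathfrak w$ we have $\chi_0^{\pm1}(R_{\mathfrak w})\neq0$, because the Frobenius eigenvalues have absolute value $q_{\mathfrak w}^{1/2}$. At a multiplicative prime $\mathfrak w\neq v$ we choose $\gamma$ with $\chi_0(\gamma)\neq1$. Since $\calL_v\neq0$, Theorem \ref{C} gives $\chi_0(\mu)\neq0$.

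The function $\psi\mapsto(\chi_0\psi)(\mu)$ on characters of $\Gamma$ is therefore a non-zero multiple of a power series $g\in\OO[[T_1,\dots,T_d]]$ with $g(0)\neq0$. Here $\OO=\Z_p[\chi_0]$, with residue field $\mathbf k$, and we may assume that the reduction $\bar g$ is non-zero.

The number of characters of $\Gamma/\Gamma^{p^n}$ at which $g$ vanishes is the $\OO$-rank of $\OO[\Gamma/\Gamma^{p^n}]/(g)$. It is thus at most
$$\dim_{\mathbf k}\ \mathbf k[[T_1,\dots,T_d]]/(\bar g,T_1^{p^n},\dots,T_d^{p^n}).$$
Let $T_1^{m_1}\cdots T_d^{m_d}$ be the least monomial of $\bar g$ in the graded lexicographic order. The quotient is spanned by the monomials not divisible by it, so its dimension is at most $(m_1+\dots+m_d)\,p^{(d-1)n}$.

The inertia group of $v$ in $\Gamma$ is infinite, so the characters $\psi$ unramified at $v$ also number $O(p^{(d-1)n})$. For every remaining $\psi$, the character $\chi=\chi_0\psi$ is ramified at $v$ and $\chi(\mu)\neq0$. Theorem \ref{C} gives $\langle\calP(\chi),\calP(\chi^{-1})\rangle\neq0$. By \eqref{defP} and bilinearity, $\chi$ is non-degenerate.

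Finally, the restriction of $g$ to the characters of $\Gamma'$ is a non-zero power series in one variable. It has finitely many zeros by Weierstrass preparation. Only finitely many characters of $\Gamma'$ are unramified at $v$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We use the following case of \cite[Theorem 1.4]{CV07}. Let $A/F$ be a modular elliptic curve without complex multiplication, with conductor $N$ prime to the discriminant of $E/F$, and let $v'$ be a prime of $F$. Suppose that
$$d+\#\{w\neq v'\ \text{inert in }E:\ \ord_w(N)\text{ is odd}\}$$
is even. Then for every large $m$ there is a ring class character $\chi_0$ of conductor $v'^m$ which is trivial on the torsion subgroup of the Galois group of the ring class tower of conductor $v'^\infty$, and which satisfies $L(A_E,\chi_0,1)\neq0$.

In our situation $A$ has no complex multiplication, because it has a multiplicative prime. The set just displayed consists of $v$ together with the set in the statement of Theorem \ref{A}, so the parity condition holds. The resulting character $\chi_0$ factors through $\Gamma$. It is ramified at $v'$ and unramified at $v$. Theorem \ref{B} applies to it, and multiplication by $\chi_0$ permutes the characters of $\Gamma/\Gamma^{p^n}$ for all large $n$.
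\end{proof}

\appendix
\section{Local toric periods}

\begin{lemm}\label{local}
Let $w\mid p$, and let $\chi$ be a finite order character of $E_w^\times/F_w^\times$, assumed to be ramified if $A$ has multiplicative reduction at $w$. Let $\lambda\neq0$ be a linear form on $\pi_w$ satisfying $\lambda(t\xi)=\chi(t)^{-1}\lambda(\xi)$ for all $t\in E_w^\times$, and let $0\neq f\in\pi_w^{U_w}$. Then $\lambda(D_{w,n}f)\neq0$ for all large $n$.
\end{lemm}

\begin{proof}
Let $c\geq0$ be minimal such that $\chi$ is trivial on $\OO_{w,c}^\times$. For $n\geq\max\{c,1\}$, Lemma \ref{trace} gives $\lambda(D_{w,n}f)=q_w\lambda(D_{w,n+1}f)$. So it suffices to treat $n=\max\{c,1\}$. The vectors $\omega f$, for $\omega\in\Omega_w$, span $\pi_w$, so $\lambda$ does not kill all of them.

\emph{Multiplicative reduction.} Here $c\geq1$, and $\lambda(\omega f)=0$ for every edge $\omega$ fixed by $\OO_{w,c-1}^\times$. Up to orientation, every other edge is a translate of some $(x_{n-1},x_n)$ with $n\geq c$. If $\lambda(D_{w,c}f)$ were zero, then $\lambda$ would vanish on those too, which is impossible.

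\emph{Good reduction.} Put $h_n=\lambda(x_nf)$. These numbers are not all zero. We have $h_n=0$ for $n<c$, and \eqref{rel1} gives
$$q_wh_{n+1}=a_wh_n-h_{n-1}\qquad(n\geq\max\{c,1\}).$$
If $c\geq1$, it follows that $h_c\neq0$, and $\lambda(D_{w,c}f)=\alpha_w^{-c}h_c\neq0$.

If $c=0$, the relation \eqref{rel1} at $x_0$ reads
$$a_wh_0=(q_w+1-s)h_1+\beta h_0,\qquad \beta=\sum_{\mathfrak w}\chi(\varpi_{\mathfrak w})^{-1},$$
where the sum runs over the $s$ primes of residue degree one over $w$. Hence $h_0\neq0$. Suppose that $\lambda(D_{w,1}f)=0$, that is, $h_1=\alpha_w^{-1}h_0$. Using $a_w\alpha_w=\alpha_w^2+q_w$, we obtain
$$\alpha_w^2-\beta\alpha_w+s-1=0.$$
For $s=0,1,2$ this gives respectively $\alpha_w^2=1$, $\alpha_w=\chi(\varpi_{\mathfrak w})^{-1}$, and $\alpha_w=\chi(\varpi_{\mathfrak w})^{\pm1}$. In each case $\alpha_w$ is a root of unity, contradicting $|\alpha_w|=q_w^{1/2}$.
\end{proof}

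\end{document}
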